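\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\x}{\times}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{oqn}[thm]{Question}
\numberwithin{equation}{section}

\title{Higher multiplicity singularities in mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

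\begin{document}
\maketitle

\begin{abstract}
We show that for every integer $k\ge2$, there is a unit-regular, cyclic, integral Brakke flow in $\R^3$ that starts from a smooth, closed, embedded surface and develops a spherical singularity of multiplicity $k$. This flow has multiplicity $k$ throughout one interval of time, and is singular throughout another. Moreover, the phenomenon is robust under perturbation of a finite-parameter family of initial conditions. Thus the multiplicity one and partial regularity theorems of Bamler-Kleiner do not extend from almost regular flows to all such Brakke flows.
\end{abstract}

\section{Introduction}\label{sect_intro}

A closed surface in $\R^3$ moving by mean curvature flow (MCF) becomes singular in finite time. Brakke \cite{Bra} introduced a measure theoretic notion of solution that continues past the singularities. Nowadays one usually works with integral Brakke flows that are \emph{unit-regular} and \emph{cyclic}, which we call \emph{standard}. The first condition prevents a smooth sheet of multiplicity one from vanishing suddenly, and the second rules out triple junctions. Standard flows exist for every smooth closed initial surface and are closed under limits \cite{Ilm94,Whi09,SW}. They are the flows used in the theory of generic MCF \cite{CCMS}.

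By the monotonicity formula of Huisken \cite{Hui90} and the work of Ilmanen \cite{Ilm95}, a singularity is modeled on a self-shrinker with an integer multiplicity. So the question of which singularities can arise has two parts: which shrinkers, and which multiplicities. On the first part, Chu-Sun \cite{CS} showed that certain one-parameter families of tori cannot avoid a singularity other than the multiplicity one sphere and cylinder. They identified it as a genus one singularity under an entropy bound that excludes multiplicity.

The second part is as old as the subject. Brakke's regularity theorem assumes unit density, and Ilmanen \cite{Ilm95} conjectured that embedded flows have multiplicity one. Bamler-Kleiner \cite{BK} proved this conjecture for \emph{almost regular} flows, which include smooth flows and the innermost and outermost flows of any closed embedded surface. They also showed that these flows have a small singular set. However, MCF is not unique after certain singularities \cite{IW,Ket}, and almost regular flows are smooth with multiplicity one at almost every time \emph{by definition}. Whether every standard flow from a smooth, closed, embedded surface has these properties was left open. Recently, Hoffman-Mart\'in-White \cite{HMW} and Chen \cite{Chen} found continuations whose genus jumps up, but those continuations are smooth and have multiplicity one. In this paper, we show that the answer is no. To the best of our knowledge, we obtain the first Brakke flows that start from a smooth, closed, embedded surface and develop higher multiplicity.

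Let us first describe the heuristics, for multiplicity two. Take four nested spheres that are very close together, and join consecutive ones by many small necks near a common point. If the surface is tuned correctly, all the necks collapse into that point at the same time, and the four sheets touch there. From this point we let the four sheets merge into one sheet of multiplicity two. The five pieces meet along a circle. Such a junction has total multiplicity six and density three, so neither cyclicity nor unit-regularity forbids it. Merging saves area, so the circle runs around the spheres like a zipper. It leaves behind a doubled sphere, which shrinks to a point.

The following is our main theorem.

\begin{thm}\label{thm_main1}
For every integer $k\ge2$, there exist a smooth, closed, connected, embedded surface $M\subset\R^3$, a standard Brakke flow $\{\mu(t)\}_{t\ge0}$ with $\mu(0)=\cH^2\lfloor M$, and times $0<T_1<T_2<T_3<T_4$ such that:
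\begin{enumerate}
\item\label{item_first} On $[0,T_1)$ the flow is the classical MCF of $M$. At time $T_1$ it has exactly one singular point, where the tangent flow is given by a multiplicity one, asymptotically conical self-shrinker.
\item\label{item_sing} For every $t\in(T_1,T_2)$, the support of $\mu(t)$ is not a smooth closed surface.
\item For $t\in[T_3,T_4)$ we have $\mu(t)=k\,\cH^2\lfloor S'(t)$, where $S'(t)$ is a smooth flow of convex spheres that shrinks to a point at time $T_4$. The tangent flow at that point is the round sphere with multiplicity $k$.
\end{enumerate}
\end{thm}

Note that Brakke's inequality allows mass to be lost but never gained, so the multiplicity cannot simply be assigned. It has to be assembled from distinct sheets of the initial surface.

The round sphere plays no special role. Moreover, as in \cite{CS}, the behavior cannot be removed by perturbing a suitable family.

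\begin{thm}\label{thm_main2}
Let $k\ge2$, and let $\{S(t)\}_{0\le t\le T}$ be any smooth MCF of closed, connected, embedded surfaces in $\R^3$. Let $0<t_1<t_2<T$, and let $\cU$ be a $C^\infty$-neighborhood of $\{S(t)\}_{t_1\le t\le t_2}$. Then there is a smooth family $\{M^s\}_{s\in D}$ of closed, connected, embedded surfaces, with $D$ a closed finite-dimensional ball, that has the following property.

Every $C^3$-continuous family of smooth surfaces that is sufficiently $C^3$-close to $\{M^s\}_{s\in D}$ contains a surface $M$ from which there is a standard Brakke flow satisfying (\ref{item_first}) and (\ref{item_sing}) of Theorem \ref{thm_main1}, and
\[
\mu(T_1+t)=k\,\cH^2\lfloor S'(t)\quad\text{for all }t\in[t_1,t_2],
\]
where $\{S'(t)\}_{t_1\le t\le t_2}$ is a smooth MCF in $\cU$.
\end{thm}

\begin{cor}\label{cor_main}
For every $k\ge2$, each of the following occurs for some standard Brakke flow starting from a smooth, closed, connected, embedded surface in $\R^3$.
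\begin{enumerate}
\item Throughout an interval of time, the tangent flow at every point of the support is a static plane of multiplicity $k$.
\item Some tangent flow is a shrinking cylinder of multiplicity $k$.
\item The flow disappears suddenly, at a time when it is a smooth surface of positive area and multiplicity $k$.
\end{enumerate}
\end{cor}

\begin{rmk}
These results do not conflict with \cite{BK}. Our flows are not almost regular, and the same initial surfaces also have innermost and outermost flows, to which \cite{BK} applies. What we show is that a restriction beyond unit-regularity and cyclicity is necessary. We do not claim that our flows are limits of the Allen-Cahn equation. The smooth junction described above is only a guide: the proofs use no regularity of it.
\end{rmk}

\subsection{Main ideas: Phases that remember the sheets}

Put $N=k+2$. We need a way to force $N$ sheets to merge into one sheet of multiplicity $k$, while preventing them from cancelling in pairs.

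Chu-Sun \cite{CS} follow homology classes of the complement of a flow through spacetime. We use the analogous bookkeeping in degree zero. Before time $T_1$ the complement of the surface has two components, but at time $T_1$ it has $N+1$. We label them $0,\dots,N$ from the outside in, and we let the labels determine the multiplicity.

\begin{quote}
{\bf Phases.} (\S\ref{sect_phase}.) An interface between the phases $i$ and $j$ has multiplicity $|i-j|$, with one exception: an interface between $0$ and $N$ has multiplicity $N-2$.
\end{quote}

These numbers satisfy the triangle inequality, so Ilmanen's elliptic regularization produces a Brakke flow. They have the same parity as $i-j$, so the flow is cyclic. Finally, the only way to pass from phase $0$ to phase $N$ at a cost less than $N$ is through a single sheet of multiplicity $k$. So an \emph{upper} bound on the mass forces the sheets to coincide.

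Elliptic regularization with several phases was used by Schulze-White \cite{SW} for flows with triple edges, and the role of the triangle inequality is familiar from the theory of immiscible fluids \cite{Whi96}. The new point is the choice of the exceptional interface.

\subsection{Outline of proofs}

\subsubsection{Bringing the sheets together}
Shao-Zou \cite{SZ} constructed shrinkers with $N$ conical ends that are close to a plane. Their theorem is the only recent result on which our proofs depend. We construct a closed flow that has one of these singularities, and whose singular time-slice consists of $N$ sheets close to $S(0)$. Closed flows with a prescribed conical tangent flow were constructed by Lee-Zhao \cite{LZ} and Chen-Lee-Sun-Zhao \cite{CLSZ}. Since we need to prescribe the whole singular slice and to perturb the initial condition, we give a proof. It patches an inner and an outer linear inverse, as Chen \cite{Chen} does for outgoing flows.

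\subsubsection{Merging the sheets}
We insert a tiny disc of multiplicity $k$ at the singular point, and show that the resulting mass deficit spreads to a definite scale. Then we let the radius of the disc go to zero. The idea of opening a hole at a flat singular point is due to Stuvard-Tonegawa \cite{ST}, building on Brakke's expanding holes lemma; see also Motegi \cite{Mot}. Our estimate comes from compactness and the constancy theorem, and is a parabolic relative of the dichotomy between big and small expanders in \cite{HMW}.

\subsubsection{Regularity of the merged sheet}
At this stage the flow is only weakly close to $k$ times a smooth flow. In general this implies no regularity. Using the phases, we prove that the multiplicity is exactly $k$ almost everywhere. We can then divide by $k$ and apply Brakke's theorem.

\subsection{Open questions}

\begin{oqn}
Can higher multiplicity occur in a limit of almost regular flows of unbounded genus, all starting from one smooth closed surface? Can it occur in a limit of the scalar Allen-Cahn equation with smooth, closed, embedded initial interface?
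\end{oqn}

\begin{oqn}
Does every closed or asymptotically conical shrinker occur with every multiplicity? For genus one, this would follow from Theorem \ref{thm_main2} and the interpolation argument of \cite{CS} for some shrinker, if the merged surface could be chosen to depend continuously on $S(0)$.
\end{oqn}

\subsection{Organization}
In \S\ref{sect_prelim}, we collect the facts we use about Brakke flows and shrinkers. In \S\ref{sect_phase}, we define phase flows and prove that they exist. In \S\ref{sect_merge}, we show that sheets merge. In \S\ref{sect_glue}, we construct the flow before the singular time. In \S\ref{sect_proof}, we prove the main theorems.

\section{Preliminaries}\label{sect_prelim}

\subsection{Weak solutions of MCF}

An \emph{integral Brakke flow} is a family $\cM=\{\mu(t)\}$ of Radon measures with two properties. For a.e.\ $t$, $\mu(t)$ is the weight of an integral varifold with mean curvature $\vec H\in L^2_\loc$. For all $s<t$ and all compactly supported $C^2$ functions $\phi\ge0$ on spacetime,
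\[
\mu(t)(\phi)-\mu(s)(\phi)\le\int_s^t\!\!\int\big(-\phi|\vec H|^2+\nabla\phi\cdot\vec H+\partial_t\phi\big)\,d\mu\,dt'.
\]
The vector $\vec H$ is a.e.\ perpendicular to the tangent plane \cite[5.8]{Bra}. We write $\spt\cM$ for the closure of $\bigcup_t\spt\mu(t)\x\{t\}$. Balls $B_r(x)$ are open, and $B_r=B_r(0)$. For $X=(x,t)$, put
\[
F_{x,r}(\mu)=\frac1{4\pi r^2}\int e^{-|y-x|^2/4r^2}d\mu(y),\qquad \Theta(X,r)=F_{x,r}(\mu(t-r^2)).
\]
The flow is \emph{unit-regular} if it is smooth with multiplicity one in a spacetime neighborhood, both forward and backward, of every point at a positive time where $\lim_{r\to0}\Theta(X,r)=1$. It is \emph{cyclic} if for a.e.\ $t$ the mod $2$ chain of $\mu(t)$ has no boundary.

We use the following standard facts.

\begin{enumerate}[label=(B\arabic*),leftmargin=*]
\item\label{B_cpt} \emph{Compactness} \cite{Bra,Ilm94}. We have $\mu(t)(B_R)\le8\mu(0)(B_{R'})$, where $R'=(2R^2+8t)^{1/2}$. For $\phi\in C_c^2(\R^3)$ with $\phi\ge0$, the function $\mu(t)(\phi)-Ct$ is non-increasing, where $C$ depends only on $\phi$ and a local mass bound. A sequence of integral Brakke flows $\cM^j$ with locally bounded masses has a subsequence that converges at every time to an integral Brakke flow $\cM$. After the initial time, limits of points of $\spt\cM^j$ lie in $\spt\cM$. Unit-regularity \cite[Theorem 4.2]{SW} and cyclicity \cite[Theorem 4.2]{Whi09} pass to the limit. The compactness statements also hold for hypersurfaces in open subsets of $\R^4$.

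\item\label{B_avoid} \emph{Avoidance} \cite[\S10]{Ilm94}. The support of an integral Brakke flow stays disjoint from any smooth closed flow from which it is initially disjoint. We use two consequences. If all limit points of the sets $\spt\mu^j(0)$ lie in a plane $\Pi$, then all limit points of $\spt\cM^j$ lie in $\Pi\x[0,\infty)$; here the barriers are large spheres. If $\spt\mu^j(0)$ lies within distance $o(1)$ of $S(0)$, where $\{S(t)\}_{0\le t\le T}$ is a smooth closed flow, then $\spt\cM^j$ lies within distance $o(1)$ of its track for $t\le T$; here the barriers are the flows of surfaces parallel to $S(0)$.

\item\label{B_mono} \emph{Monotonicity} \cite{Hui90,Ilm95}. For a flow with finite mass or bounded area ratios, $\Theta(X,r)$ is non-decreasing in $r$. If it is constant in $r$, then for a.e.\ $s<t$,
\[
\vec H(y)+\frac{(y-x)^\perp}{2(t-s)}=0\quad\text{for $\mu(s)$-a.e.\ }y.
\]

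\item\label{B_reg} \emph{Brakke's regularity theorem} \cite{Bra,KT,Ton}. Suppose integral Brakke flows converge, in an open subset of spacetime, to a smooth flow of multiplicity one. Then on each compact subset they are eventually smooth with multiplicity one, and they converge smoothly.
\end{enumerate}

\begin{lem}\label{lem_const}
Let $S(t)$ be a static plane or a smooth flow of closed connected surfaces, and let $\{\nu(t)\}$ be an integral Brakke flow supported in $S(t)$. Then there is a non-increasing, integer valued function $\theta$ such that $\nu(t)=\theta(t)\cH^2\lfloor S(t)$ for a.e.\ $t$. Moreover, $\nu(t)\le\theta(t-)\cH^2\lfloor S(t)$ for every $t$ after the initial time.
\end{lem}

\begin{proof}
For a.e.\ $t$, the first variation of $\nu(t)$ vanishes on vector fields tangent to $S(t)$, because $\vec H$ is perpendicular. So the multiplicity is a constant $\theta(t)$, and $\vec H$ is the mean curvature of $S(t)$. Given $\phi\ge0$, put $f(t)=\nu(t)(\phi)$ and $a(t)=\int_{S(t)}\phi$. On any interval where $a>0$, Brakke's inequality reads $f(t)-f(s)\le\int_s^tfa'/a$. Hence $f/a$ is non-increasing there, which gives both claims.
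\end{proof}

\subsection{Shrinkers with many flat ends}

A \emph{self-shrinker} is a surface $\Sigma$ such that $\Sigma(t)=\sqrt{-t}\,\Sigma$, $t<0$, is a MCF. We call a properly embedded shrinker \emph{asymptotically conical} if, as $t\uparrow0$, $\Sigma(t)$ converges smoothly and with multiplicity one in $\R^3\setminus\{0\}$ to a cone $C$ with smooth embedded link. The flow is then smooth up to $t=0$ away from the origin.

\begin{thm}[Shao-Zou \cite{SZ}]\label{thm_SZ}
Let $N\ge2$. For all large $m$, there is a connected, asymptotically conical shrinker $\Sigma_m\subset\R^3$ with $N$ ends that is invariant under the rotation by $2\pi/m$ about the $x_3$-axis. As $m\to\infty$, $\Sigma_m$ converges as a varifold to the plane $\{x_3=0\}$ with multiplicity $N$.
\end{thm}

This is the main theorem of \cite{SZ} with $2J+1=N$. Conical ends converge smoothly to their cones by \cite{Wang}, and distinct ends have disjoint links by the strong maximum principle.

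Given $\Gamma\subset S^1\x\R$, we write $C(\Gamma)=\{(re^{i\vartheta},rh):r\ge0,\ (\vartheta,h)\in\Gamma\}$.

\begin{lem}\label{lem_cone}
For each $N\ge2$ there is $L<\infty$ with the following property. For every $\eps\in(0,1)$, there is a connected, asymptotically conical shrinker with cone $C(\Gamma)$, where $\Gamma\subset S^1\x(-\eps,\eps)$ consists of $N$ disjoint, non-contractible, simple closed curves. Moreover, $\Gamma$ is smoothly isotopic in $S^1\x(-\eps,\eps)$ to $N$ horizontal circles, through curves of total length at most $L$.
\end{lem}

\begin{proof}
Let $C_m$ be the cone of $\Sigma_m$. Shrinkers have locally bounded mean curvature, so the monotonicity formula for varifolds shows that all limit points of $\Sigma_m$ lie in $\{x_3=0\}$. Apply \ref{B_avoid} and \ref{B_cpt} to the flows $\Sigma_m(t)$, $-1\le t\le0$. For large $m$, we get $C_m=C(\Gamma)$ with $\Gamma\subset S^1\x(-\eps,\eps)$, and
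\[
\operatorname{length}(\Gamma)\le2\cH^2(C_m\cap B_2)\le16\,\cH^2(\Sigma_m\cap B_4)\le16(16\pi N+1).
\]
If $m>N$, each component of $\Gamma$ is preserved by a non-trivial rotation. If it bounded a disc in $S^1\x\R$, that rotation would have a fixed point in the disc, which is impossible.

Now run curve shortening flow on $\Gamma$ in the flat cylinder. The curves stay disjoint, stay in $S^1\x(-\eps,\eps)$, and get shorter. By Grayson \cite{Gra}, the flow exists for all time and the curvature tends to zero. So the curves eventually become graphs over $S^1$ of slope less than one. We then interpolate linearly to horizontal circles in the same order.
\end{proof}

\section{Phase functions and phase flows}\label{sect_phase}

From now on we fix $k\ge2$, and put $N=k+2$ and $A=\{0,\dots,N\}$. For $i,j\in A$, define
\[
d(i,j)=\begin{cases}k&\text{if }\{i,j\}=\{0,N\},\\|i-j|&\text{otherwise.}\end{cases}
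\]
This is the distance in $\mathbb Z/(2N-2)\mathbb Z$, so it is a metric. Note that $d(i,j)\equiv i-j$ mod $2$. Note also that a chain of steps from $0$ to $N$ has length at least $k$, and has length at least $N$ unless one of its steps is between $0$ and $N$.

\subsection{Phase functions}

A \emph{phase function} on an open subset of $\R^n$ is a function $u\in BV_\loc$ with values in $A$. We refer to \cite{AFP} for $BV$ functions. If $J_u$ is the jump set and $u^\pm$ are the two traces, we define
\[
e(u)=d(u^+,u^-)\,\cH^{n-1}\lfloor J_u.
\]
This is the weight of an integral varifold. It is cyclic, because its mod $2$ chain is the boundary of $\{u\text{ is odd}\}$.

\begin{lem}\label{lem_lsc}
Let $u_j$ be phase functions with $e(u_j)\le\mu_j$, where the Radon measures $\mu_j$ converge to $\mu$. Then a subsequence converges in $L^1_\loc$ to a phase function $u$, and $e(u)\le\mu$.
\end{lem}

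\begin{proof}
Since $|Du_j|\le Ne(u_j)$, the first claim is $BV$ compactness. For $c\in A$, the triangle inequality gives $|D\,d(u_j,c)|\le e(u_j)$. Hence $|D\,d(u,c)|\le\mu$. On the part of $J_u$ where $u^-=c$, the left side equals $e(u)$.
\end{proof}

Fix $\kappa\in(0,\frac1{4N})$ so small that
\[
c_\kappa:=e^{-\kappa}(1-e^{-1/4\kappa})>1-\tfrac1{2N}.
\]
We say that a phase function $u$ on $\R^3$ is \emph{split in $B_r(x)$ by the unit vector $n$} if, inside this ball, $u=0$ where $(y-x)\cdot n>\kappa r$ and $u=N$ where $(y-x)\cdot n<-\kappa r$.

\begin{lem}\label{lem_lines}
Suppose $u$ is split in $B_r(x)$, and let $\ell=\sqrt\kappa\,r/2$. Then $F_{x,\ell}(e(u))>k-\frac12$. If the set $\{y\in J_u\cap B_r(x):\{u^+,u^-\}=\{0,N\}\}$ has zero area, then $F_{x,\ell}(e(u))>N-\frac12$.
\end{lem}

\begin{proof}
Consider the lines parallel to $n$ at distance less than $r/2$ from $x$. By the slicing theory of $BV$ functions, on almost every such line $u$ passes from $N$ to $0$ through finitely many jumps. These occur at points of $J_u$ with $|(y-x)\cdot n|\le\kappa r$, and have the same traces as $u$. The sum of their lengths in the metric $d$ is at least $k$, and at least $N$ in the second case. By the area formula, $F_{x,\ell}(e(u))$ is at least $kc_\kappa$, or $Nc_\kappa$ respectively.
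\end{proof}

\subsection{Phase flows}

\begin{defn}\label{defn_phase_flow}
A \emph{phase flow} is a standard Brakke flow $\cM=\{\mu(t)\}_{t\ge0}$ in $\R^3$ with finite mass, together with phase functions $u(t)$ that depend continuously on $t\ge0$ in $L^1_\loc$, such that
\[
e(u(t))\le\mu(t)\quad\text{for every }t\ge0.
\]
\end{defn}

In a phase flow, $u(t)$ is constant on each component of $\R^3\setminus\spt\mu(t)$. Since $u$ is continuous in time and $A$ is finite, \emph{$u$ is locally constant on the complement of $\spt\cM$ in spacetime}. We will use this repeatedly.

\begin{thm}\label{thm_exist}
Let $u_0$ be a compactly supported phase function on $\R^3$, and let $m_0$ be the total mass of $e(u_0)$. Then there is a phase flow with $u(0)=u_0$, $\mu(0)=e(u_0)$, and
\begin{equation}\label{eq_holder}
\|u(t)-u(s)\|_{L^1}\le Nm_0|t-s|^{1/2}.
\end{equation}
\end{thm}

\begin{proof}
We follow Ilmanen's elliptic regularization \cite{Ilm94}. Write points of $\R^4$ as $(x,z)$, and let $\omega=\partial_z$. Among the phase functions $U$ on $\R^4$ with $U(x,z)=u_0(x)$ for $z<0$, minimize
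\[
I(U)=\frac1\eps\int_{\{z\ge0\}}e^{-z/\eps}\,de(U).
\]
A minimizer $U^\eps$ exists by Lemma \ref{lem_lsc}, and comparison with $u_0(x)$ gives $I(U^\eps)\le m_0$. Let $\mu^\eps=e(U^\eps)$.

\emph{Step 1: Translating flows.} Composing $U^\eps$ with diffeomorphisms shows that, in $\{z>0\}$, the varifold of $\mu^\eps$ is stationary for the weight $e^{-z/\eps}$. That is, $\vec H=-\omega^\perp/\eps$. Hence the translates $\mu^\eps(t)$ of $\mu^\eps$ by $-t\omega/\eps$, for $t\ge0$, form an integral Brakke flow in $\{z>0\}$. It is cyclic, and it is unit-regular by Allard's theorem.

\emph{Step 2: Estimates.} Let $\alpha$ and $\beta$ be the push-forwards to $(0,\infty)$, under $z$, of $|\omega^\top|^2\mu^\eps$ and $|\omega^\perp|^2\mu^\eps$. Slabs have finite mass, so we may use the vector field $\xi(z)\omega$ with $\xi\in C_c^\infty(0,\infty)$ in the first variation formula. This gives $\int\xi'\,d\alpha=\eps^{-1}\int\xi\,d\beta$. So $\alpha=g(z)\,dz$ with $g$ non-increasing, and $\beta=-\eps\,dg$. Therefore
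\[
m_0\ge I(U^\eps)=\frac{\mu^\eps(\{z=0\})}\eps-\int_0^\infty d\big(e^{-z/\eps}g\big)=\frac{\mu^\eps(\{z=0\})}\eps+g(0+).
\]
It follows that, for $0\le a<b$,
\begin{equation}\label{eq_slab}
\int_{\{z\ge0\}}|\omega^\perp|^2d\mu^\eps\le\eps m_0,\qquad\mu^\eps(\{a\le z\le b\})\le(b-a+\eps)m_0.
\end{equation}
Since $|\partial_zU^\eps|\le N|\omega^\perp|\mu^\eps$, the Cauchy-Schwarz inequality gives, for a.e.\ real $a<b$,
\begin{equation}\label{eq_L1}
\|U^\eps(\cdot,b)-U^\eps(\cdot,a)\|_{L^1(\R^3)}\le Nm_0\big(\eps(b-a)+\eps^2\big)^{1/2}.
\end{equation}

\emph{Step 3: The limit.} By \eqref{eq_slab} and \ref{B_cpt}, along a sequence $\eps\to0$ the flows $\mu^\eps(t)$ converge to a standard Brakke flow $\tilde\mu(t)$ in $\{z>0\}$. Apply Lemma \ref{lem_lsc} at rational times and use \eqref{eq_L1}. Along a subsequence, for every $t\ge0$, the functions $U^\eps(x,z+t/\eps)$ converge in $L^1_\loc(\{z>0\})$ to a phase function $u(t)$ that does not depend on $z$. We obtain $u(0)=u_0$, the estimate \eqref{eq_holder}, and
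\[
e(u(t))\x dz\le\tilde\mu(t).
\]
At $t=0$ equality holds, because by \eqref{eq_slab} the right side gives the slab $\{a<z<b\}$ mass at most $(b-a)m_0$.

Let $\phi\ge0$ be a test function in $\{z>0\}$, and let $\phi^h(x,z)=\phi(x,z-h)$ for $h>0$. Then $\mu^\eps(t)(\phi^h)=\mu^\eps(t+\eps h)(\phi)$. Since $\mu^\eps(t)(\phi)-Ct$ is non-increasing, we get
\[
\tilde\mu(t+)(\phi)\le\tilde\mu(t)(\phi^h)\le\tilde\mu(t)(\phi).
\]
So for all but countably many $t$, the measure $\tilde\mu(t)$ is a product with $dz$. Fix $\xi\in C_c^\infty(0,\infty)$ with $\xi\ge0$ and $\int\xi=1$, and define $\mu(t)(\phi)=\tilde\mu(t)(\phi(x)\xi(z))$. For a.e.\ $t$ the mean curvature of $\tilde\mu(t)$ is orthogonal to $\omega$, so $\mu(t)$ satisfies Brakke's inequality. Integrality, cyclicity and unit-regularity pass from the product to the factor. Finally, $e(u(t))\le\mu(t)$ for every $t$, with equality at $t=0$.
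\end{proof}

\section{Merging of sheets}\label{sect_merge}

\subsection{Merging at a flat singular point}

We first show that if the sheets touch at a sufficiently flat point, then there is a flow in which they start to merge at once.

\begin{prop}\label{prop_hole}
For each $\Lambda$ there is $\eps=\eps(k,\Lambda)\in(0,\frac12)$ with the following significance. Let $R>0$, and let $u_0$ be a compactly supported phase function on $\R^3$ such that:
\begin{itemize}
\item $e(u_0)(B_r)\le\Lambda r^2$ for all $r>0$.
\item In $B_R$, we have $u_0=0$ where $x_3>\eps|x|$, and $u_0=N$ where $x_3<-\eps|x|$.
\end{itemize}
Then there is a phase flow with $u(0)=u_0$ and $\mu(0)=e(u_0)$ such that
\begin{align}
\mu(t)(B_{\sqrt t})&\le(k+\tfrac12)\pi t&&\text{for }0<t\le(\eps R)^2,\label{eq_hole}\\
|x_3|&\le\kappa\max\{|x|,\sqrt t\}&&\text{for $(x,t)\in\spt\cM$ with }\max\{|x|,\sqrt t\}\le\eps R.\label{eq_flat}
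\end{align}
\end{prop}

\begin{proof}
For $0<\delta<\eps R$, let $u_0^\delta$ equal $u_0$ outside $B_\delta$, equal $0$ in $B_\delta\cap\{x_3>0\}$, and equal $N$ in $B_\delta\cap\{x_3<0\}$. With $\Lambda'=\Lambda+5\pi N$, the measure $\mu(0)=e(u^\delta_0)$ satisfies
\begin{equation}\label{eq_seed}
\begin{gathered}
\mu(0)(B_r)\le\Lambda'r^2\ \text{ for all }r,\qquad\mu(0)(B_\delta)=k\pi\delta^2,\\
\spt\mu(0)\cap B_R\subset\{|x_3|\le\eps|x|\}.
\end{gathered}
\end{equation}
We claim that, for $\eps$ small, any integral Brakke flow satisfying \eqref{eq_seed} obeys the bound in \eqref{eq_hole} for $\delta^2\le t\le(\eps R)^2$.

Suppose otherwise. Then we have counterexamples with $\eps_j\to0$, in which the bound fails at times $t_j$. Dividing $t_j$ by $4$ repeatedly, we may assume that either $t_j<4\delta_j^2$, or the bound holds at time $t_j/4$. Rescale so that $t_j=1$. Then $R_j\to\infty$. By \ref{B_cpt} and \ref{B_avoid}, a subsequence converges to an integral Brakke flow $\nu(t)$ supported in the plane $\{x_3=0\}$. In both cases there are $s\in\{0,\frac14\}$ and $r\in[\frac12,1]$ with
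\[
\nu(s)(B_r)\le(k+\tfrac12)\pi r^2.
\]
By Lemma \ref{lem_const}, for a.e.\ $t$ the measure $\nu(t)$ is the plane with an integer multiplicity $\theta(t)$. In particular $\vec H=0$, so $\nu(t)\le\nu(s)$ for $t>s$. Hence $\theta(t)\le k$ for $t>s$, and $\nu(1)(\bar B_1)\le k\pi$. This contradicts $\mu^j(1)(B_1)>(k+\frac12)\pi$, and proves the claim.

Now apply Theorem \ref{thm_exist} to $u_0^\delta$ and let $\delta\to0$. By \ref{B_cpt}, \eqref{eq_holder} and Lemma \ref{lem_lsc}, a subsequence converges to a phase flow with $u(0)=u_0$ and $\mu(0)=e(u_0)$. The bound \eqref{eq_hole} passes to the limit, since the balls are open.

Finally, suppose \eqref{eq_flat} fails for a sequence $\eps_j\to0$. We rescale so that $\max\{|x_j|,\sqrt{t_j}\}=1$, and obtain a contradiction to \ref{B_avoid}.
\end{proof}

\subsection{Regularity at multiplicity $k$}

The next result is a version of Brakke's theorem at multiplicity $k$. It fails without the phases, as $k$ nearby parallel sheets show.

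\begin{prop}\label{prop_reg}
Let $\{S(t)\}_{0\le t\le T}$ be a smooth MCF of closed, connected, embedded surfaces. Let $(\cM^j,u^j)$ be phase flows such that, as $j\to\infty$:
\begin{itemize}
\item $\mu^j(t)\to k\,\cH^2\lfloor S(t)$ for every $t\in(0,T)$.
\item For $t\le T$, $\spt\cM^j$ lies within distance $o(1)$ of the track of $S(t)$. Away from that neighborhood, $u^j=0$ outside $S(t)$ and $u^j=N$ inside $S(t)$.
\end{itemize}
Let $0<t_1<t_2<T$. Then for large $j$ we have $\mu^j(t)=k\,\cH^2\lfloor S^j(t)$ for all $t\in[t_1,t_2]$, where the $S^j(t)$ are smooth flows converging smoothly to $S(t)$.
\end{prop}

\begin{proof}
Choose compact intervals $I\subset I'\subset(0,T)$ such that $[t_1,t_2]$ lies in the interior of $I$, and $I$ in the interior of $I'$.

\emph{Step 1: Density bound.} For every $\eta>0$ there is $\bar r>0$ such that, for large $j$,
\begin{equation}\label{eq_dens}
\Theta^j(X,r)\le k+\eta\quad\text{for all }X\in\R^3\x I'\text{ and }r\le\bar r.
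\end{equation}
Indeed, for small $\bar r$ the density ratios of the smooth flow $S(t)$ at scale $\bar r$ are less than $1+\eta/2k$. The bound at scale $\bar r$ follows from the convergence, and it is uniform in $X$ by the almost monotonicity of $\mu^j(t)(\phi)$ in \ref{B_cpt}. Smaller scales follow from \ref{B_mono}.

\emph{Step 2: Flatness at all scales.} Let $X=(x,t)\in\spt\cM^j$ with $t\in I$. Call $(X,r)$ \emph{flat} if there is a unit vector $n$ such that, for all $s\in[t-r^2,t+r^2]$:
\begin{itemize}
\item every $(y,s)\in\spt\cM^j$ with $y\in B_r(x)$ satisfies $|(y-x)\cdot n|\le\kappa r$, and
\item $u^j(s)$ is split in $B_r(x)$ by $n$.
\end{itemize}
Since $S(t)$ is smooth, there is $r_0>0$ such that for each fixed $r_1\in(0,r_0)$, all pairs with $r_1\le r\le r_0$ are flat when $j$ is large. We claim that, for large $j$, all pairs with $r\le r_0$ are flat.

Suppose otherwise. Doubling the radius as often as needed, we find a subsequence of pairs $(X_j,r_j)$ with $r_j\to0$ that are not flat, while $(X_j,2r_j)$ is flat with vector $n_j\to n$. Translate $X_j$ to the origin and rescale so that $r_j=1$. By \eqref{eq_dens}, a subsequence converges to an integral Brakke flow $\{\nu(s)\}_{s\in\R}$ all of whose density ratios are at most $k$. Equivalently, $F_{y,\ell}(\nu(s))\le k$ for all $y,\ell,s$.

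By Lemma \ref{lem_lsc}, the rescaled phase functions at time $s=2$ subconverge to a phase function $u$ with $e(u)\le\nu(2)$. It is split in $B_2$ by $n$. Since $k<N-\frac12$, Lemma \ref{lem_lines} shows that the interface $E$ between the phases $0$ and $N$ has positive area. We have $\nu(2)\ge k\,\cH^2\lfloor E$. So at every point $p\in E$ where $E$ has an approximate tangent plane, and for every $r>0$, monotonicity gives
\[
k\le\liminf_{\ell\to0}F_{p,\ell}(\nu(2))\le\lim_{\ell\to0}F_{p,\sqrt{r^2+\ell^2}}(\nu(2-r^2))=\Theta((p,2),r)\le k.
\]
Choose three such points $p_0,p_1,p_2$ that are not collinear, and let $\Pi$ be the plane through them. By \ref{B_mono}, for a.e.\ $s<2$ and $\nu(s)$-a.e.\ $y$,
\[
\vec H(y)+\frac{(y-p_i)^\perp}{2(2-s)}=0,\qquad i=0,1,2.
\]
Subtracting these equations shows that a.e.\ tangent plane is parallel to $\Pi$. The first variation then vanishes on vector fields normal to $\Pi$, so $\vec H=0$. Hence $(y-p_0)^\perp=0$, that is, $y\in\Pi$. By Lemma \ref{lem_const} and the value of $\Theta$, for $s<2$ the flow $\nu(s)$ is the static plane $\Pi$ with multiplicity $k$.

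By \ref{B_cpt}, $\Pi$ contains the origin, and for large $j$ the rescaled supports in $\bar B_1\x[-1,1]$ lie within distance $\kappa$ of $\Pi$. Also $\Pi\cap B_2\subset\{|y\cdot n|\le2\kappa\}$, so $\Pi$ has a unit normal $n'$ with $n\cdot n'\ge\sqrt{1-\kappa^2}$. The two sets
\[
\{y\in B_1:\pm y\cdot n'>\kappa\}\x[-1,1]
\]
are connected and disjoint from the supports, so $u^j$ is constant on each. They contain the points $(\pm n'/2,0)$, where $u^j$ equals $0$ and $N$ respectively, by flatness at scale $2$. Thus $(X_j,r_j)$ is flat with vector $n'$. This is a contradiction, and the claim follows.

\emph{Step 3: The multiplicity.} Fix $j$ large. For a.e.\ $t\in I$ and $\mu^j(t)$-a.e.\ $x$, the measure $\mu^j(t)$ has an approximate tangent plane at $x$ with integer multiplicity
\[
\theta=\lim_{\ell\to0}F_{x,\ell}(\mu^j(t)).
\]
Since $F_{x,\ell}(\mu^j(t))=\Theta^j((x,t+\ell^2),\ell)$, \eqref{eq_dens} gives $\theta\le k+\frac12$. By Step 2 and Lemma \ref{lem_lines}, $\theta\ge k-\frac12$. So $\theta=k$.

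Therefore $\{\frac1k\mu^j(t)\}_{t\in I}$ is an integral Brakke flow. These flows converge to $S(t)$ with multiplicity one, and we conclude by \ref{B_reg}.
\end{proof}

\section{Closed flows with a prescribed singular slice}\label{sect_glue}

In this section, $\Sigma$ is an asymptotically conical shrinker with cone $C$. We let $Z\subset\R^3$ be a compact set that agrees with $C$ near the origin, and is a smooth embedded surface without boundary away from the origin.

\begin{thm}\label{thm_glue}
For each $\eta_0>0$, there are $\delta>0$ and a smooth family $\{M^s\}_{s\in D}$ of closed embedded surfaces, with $D$ a closed finite-dimensional ball, that has the following property. Every $C^3$-continuous family of smooth surfaces that is sufficiently $C^3$-close to it contains the initial slice of a smooth embedded MCF $\{M(t)\}_{-\delta\le t<0}$ such that:
\begin{enumerate}
\item The flow extends smoothly to $t=0$ away from the origin, and its tangent flow at $(0,0)$ is $\Sigma(t)$ with multiplicity one.
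\item As $t\uparrow0$, $\cH^2\lfloor M(t)\to\cH^2\lfloor\Phi(Z)$. Here $\Phi$ is a homeomorphism of $\R^3$, smooth away from the origin, with $\Phi(0)=0$ and $\Lip(\Phi-\id)\le\eta_0$.
\end{enumerate}
The surfaces $M^s$ are diffeomorphic to the surface obtained from $Z$ by replacing a neighborhood of the origin with a large compact piece of $\Sigma$.
\end{thm}

\subsection{Setting and notations}

After scaling, we may assume $Z\cap B_4=C\cap B_4$. Write the mean curvature vector of $Z$ as $H_Zn$. For small $|t|$, in $B_4\setminus B_1$ the surface $\Sigma(t)$ is the normal graph over $C$ of a smooth function $h=tH_Z+O(t^2)$. Let $\chi$ be a cutoff that equals $1$ on $B_{5/2}$ and is supported in $B_3$. We define $\bar M(t)$ to be $\Sigma(t)$ in $B_2$, and the normal graph over $Z$ of $\chi h+(1-\chi)tH_Z$ elsewhere. The error
\[
\mathcal E=(\vec H-\partial_tx)\cdot n
\]
of this family is smooth. It vanishes in $B_2$, and it vanishes at $t=0$.

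Put $\rho=(|x|^2+|t|)^{1/2}$. Both $\Sigma(t)$ and $\bar M(t)$ have uniformly bounded geometry at scale $\rho$, and have tubular neighborhoods of width comparable to $\rho$. Fix $\alpha\in(0,1)$. For a function on either family over $[-\delta,0)$, take its parabolic $C^{l,\alpha}$ norm on the backward parabolic neighborhood of $(x,t)$ of size $c\rho(x,t)$, with lengths measured in units of $\rho(x,t)$. Here $c$ is a small constant. Given $\gamma\in(1,2)$, we define three Banach spaces:
\begin{itemize}
\item $\cX_\delta$ is normed by the supremum of $\rho^{-\gamma}$ times these local norms, with $l=2$.
\item $\cY_\delta$ is normed in the same way with $\rho^{2-\gamma}$ and $l=0$.
\item $\cW_\delta$ is the space of functions on the slice $t=-\delta$ with the weight $\rho^{-\gamma}$ and $l=2$.
\end{itemize}
Constants below are independent of $\delta$.

Let $P=\partial_t-\Delta-|A|^2$, where the time derivative is taken along the normal motion and $|A|$ is the norm of the second fundamental form. The normal graph of $v$ over $\bar M(t)$ is a MCF if and only if
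\begin{equation}\label{eq_graph}
Pv=\mathcal E+Q(v).
\end{equation}
Here $\rho Q(v)$ is a smooth function of $(v/\rho,\nabla v,\rho\nabla^2v)$ that vanishes to second order, with coefficients bounded at scale $\rho$. Since $\gamma>1$ and $\rho$ is bounded on $\bar M(t)$, for small $v,v'$ we have
\begin{equation}\label{eq_Q}
\|Q(v)-Q(v')\|_{\cY_\delta}\le C(\|v\|_{\cX_\delta}+\|v'\|_{\cX_\delta})\|v-v'\|_{\cX_\delta}.
\end{equation}
Also $\|\mathcal E\|_{\cY_\delta}\le C\delta^{1-\alpha/2}$, since $\mathcal E$ vanishes at $t=0$.

\subsection{The linear equation}

\begin{lem}\label{lem_inner}
There are $\gamma\in(1,2)$ and $\psi_1,\dots,\psi_K\in C_c^\infty(\Sigma)$ with the following property. Put $\psi_i^\delta(x)=\delta^{\gamma/2}\psi_i(x/\sqrt\delta)$. On the flow $\Sigma(t)$, for $f\in\cY_\delta$ and $w\in\cW_\delta$, there are $v\in\cX_\delta$ and $a\in\R^K$, depending linearly on $(f,w)$, such that
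\begin{equation}\label{eq_linear}
Pv=f,\qquad v(-\delta)=w+\sum_ia_i\psi_i^\delta,\qquad\|v\|+|a|\le C(\|f\|+\|w\|).
\end{equation}
\end{lem}

\begin{proof}
By scaling we may assume $\delta=1$. We also assume $\|f\|+\|w\|\le1$. Put $y=x/\sqrt{-t}$, $\tau=-\log(-t)$, $\tilde v=v/\sqrt{-t}$ and $\tilde f=\sqrt{-t}f$. The equation becomes
\[
(\partial_\tau-\mathcal L)\tilde v=\tilde f,\qquad\mathcal L=\Delta_\Sigma-\tfrac12y\cdot\nabla+|A|^2+\tfrac12.
\]
Since $|A|$ is bounded, $-\mathcal L$ is self-adjoint with discrete spectrum in the Gaussian $L^2$ space of $\Sigma$ (see \cite[Appendix B]{BW}). Let $\lambda_1\le\dots\le\lambda_K\le0<\lambda_{K+1}\le\cdots$ be the eigenvalues, with orthonormal eigenfunctions $\varphi_l$. Choose $0<\sigma<\min\{\frac12,\lambda_{K+1}\}$ and put $\gamma=1+2\sigma$. Then
\[
|\tilde f|\le e^{-\sigma\tau}(1+|y|^2)^{(\gamma-2)/2}.
\]
Choose $\psi_i\in C_c^\infty(\Sigma)$ so close to $\varphi_i$ in $L^2$ that the matrix $(\langle\psi_i,\varphi_l\rangle)_{i,l\le K}$ is invertible. Define $a$ by
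\[
\Big\langle w+\sum_ia_i\psi_i,\varphi_l\Big\rangle=-\int_0^\infty e^{\lambda_ls}\langle\tilde f(s),\varphi_l\rangle\,ds,\qquad l\le K.
\]
Then $|a|\le C$. Let $\tilde v$ be the solution given by Duhamel's formula with initial value $w+\sum a_i\psi_i$. For $l\le K$,
\[
\langle\tilde v(\tau),\varphi_l\rangle=-\int_\tau^\infty e^{\lambda_l(s-\tau)}\langle\tilde f(s),\varphi_l\rangle\,ds=O(e^{-\sigma\tau}).
\]
The remaining part of $\tilde v$ is $O(e^{-\sigma\tau})$ in $L^2$, because $\lambda_{K+1}>\sigma$. By local parabolic estimates, $|\tilde v|\le C_Re^{-\sigma\tau}$ on $\Sigma\cap \bar B_R$ for each $R$.

On the ends, $|A|$ and $|y^\perp|$ are $O(|y|^{-1})$. So for each real $p$,
\[
(\partial_\tau-\mathcal L)\big(e^{-\sigma\tau}|y|^p\big)=e^{-\sigma\tau}\Big(\frac{p-\gamma}2|y|^p+O(|y|^{p-2})\Big).
\]
Put $b=e^{-\sigma\tau}(|y|^\gamma-C_1|y|^{\gamma-2})$. Choosing first $C_1$ and then $R$ large, we have on $\{|y|\ge R\}$
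\[
(\partial_\tau-\mathcal L)b\ge e^{-\sigma\tau}|y|^{\gamma-2},\qquad b\ge\tfrac12e^{-\sigma\tau}|y|^\gamma.
\]
For $C$ large, the functions $(\pm\tilde v-Cb)_+$ are subsolutions in this region that vanish on its parabolic boundary. They vanish identically, by the Gaussian energy estimate and Gr\"onwall's inequality. Hence $|v|\le C\rho^\gamma$. Schauder estimates at scale $\rho$, up to the initial time, now give $\|v\|_{\cX_1}\le C$.
\end{proof}

\begin{lem}\label{lem_global}
For small $\delta$, the conclusion of Lemma \ref{lem_inner} holds on $\bar M(t)$, with the same $\gamma$ and $\psi_i^\delta$.
\end{lem}

\begin{proof}
We take $\delta$ so small that each $\psi_i^\delta$ is supported in $B_1$. Choose cutoffs as follows:
\begin{itemize}
\item $\zeta=1$ on $B_1$, and $\zeta$ is supported in $B_{5/4}$.
\item $\chi_1=1$ on $B_{3/2}$, and $\chi_1$ is supported in $B_2$.
\item $\chi_2=0$ on $B_{1/2}$, and $\chi_2=1$ outside $B_{3/4}$.
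\end{itemize}
Let $(v_1,a)$ be given by Lemma \ref{lem_inner} for the data $(\zeta f,\zeta w)$. Let $v_2$ solve $Pv_2=(1-\zeta)f$ on $\bar M(t)\setminus B_{1/4}$, with initial value $(1-\zeta)w$ and zero boundary values. This region is smooth up to $t=0$ and the data vanish near its boundary, so Schauder theory bounds $v_2$ uniformly in $\delta$.

The function $v=\chi_1v_1+\chi_2v_2$ has initial value $w+\sum a_i\psi_i^\delta$, and
\[
Pv=f+\mathcal R(f,w),\qquad\mathcal R(f,w)=[P,\chi_1]v_1+[P,\chi_2]v_2.
\]
Each commutator is a first order operator supported in a fixed annulus, near which the corresponding $v_i$ vanishes at $t=-\delta$. Since $v_i$ is bounded there in parabolic $C^{2,\alpha}$, interpolation gives
\[
\|\mathcal R(f,w)\|_{\cY_\delta}\le C\delta^{\alpha/2}(\|f\|+\|w\|).
\]
For small $\delta$, we solve $f'+\mathcal R(f',w)=f$ by a Neumann series, and apply the construction to $(f',w)$.
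\end{proof}

\subsection{Proof of Theorem \ref{thm_glue}}

Write $v=G(f,w)$ for the solution from Lemma \ref{lem_global}, and let $C_0$ be the constant in \eqref{eq_linear}. Fix $\eta>0$ small, and then $\delta$ so small that $\|\mathcal E\|\le\eta$. By \eqref{eq_Q}, if $\|w\|\le\eta$ then
\[
v\mapsto G(\mathcal E+Q(v),w)
\]
is a contraction of the closed ball of radius $3C_0\eta$ in $\cX_\delta$. Its fixed point solves \eqref{eq_graph} with initial value $w+\sum a_i(w)\psi_i^\delta$. Here $a(w)$ depends continuously on $w$, and $|a(w)|\le3C_0\eta$.

Let $D=\{s\in\R^K:|s|\le3C_0\eta\}$, and let $M^s$ be the normal graph of $\sum s_i\psi_i^\delta$ over $\bar M(-\delta)$. A nearby family consists of the graphs of $w(s)+\sum s_i\psi_i^\delta$, where $w:D\to\cW_\delta$ is continuous and $\|w(s)\|\le\eta$. By Brouwer's theorem, there is $s\in D$ with $a(w(s))=s$. For this $s$, let $M(t)$ be the graph of the corresponding fixed point $v$. Then $M(-\delta)$ belongs to the given family.

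The surfaces $M(t)$ are embedded because $\eta$ is small. By parabolic regularity they are smooth, up to $t=0$ away from the origin. Since $\|v\|_{\cX_\delta}$ is finite and $\gamma>1$, the parabolic rescalings of $M(t)$ at $(0,0)$ converge to $\Sigma(t)$. The area of $M(t)\cap B_r$ is $O(r^2)$, so as $t\uparrow0$ the area measures converge to that of the graph of $v(\cdot,0)$ over $Z$.

Finally, $|v(y,0)|/|y|+|\nabla v(y,0)|\le C\eta$. Fix a cutoff $\xi$ with $\xi(0)=1$, supported in a small interval about $0$. Define
\[
\Phi(y+zn(y))=y+\big(z+\xi(z/|y|)\,v(y,0)\big)n(y)
\]
on the tubular neighborhood of $Z\setminus\{0\}$, and $\Phi=\id$ elsewhere. Then $\Phi(Z)$ is the graph of $v(\cdot,0)$, and $\Lip(\Phi-\id)\le C\eta$. For small $\eta$ this is at most $\min\{\eta_0,\frac12\}$, so $\Phi$ is a homeomorphism. \qed

\section{Proof of main theorems}\label{sect_proof}

\subsection{Proof of Theorem \ref{thm_main2}}

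After a rigid motion, we may assume that $0\in S(0)$ and that the outward unit normal there is $e_3$. In this subsection, $C$ and $\Lambda$ denote constants independent of $j$.

\subsubsection{The singular slices}
Choose $\eps_j\to0$ and $r_j\to0$. Near the origin, $S(0)$ is the graph of a function that vanishes to second order. Cutting this function off at scale $r_j$, we obtain surfaces $S_j$ that agree with $\{x_3=0\}$ in $B_{3r_j}$, have uniformly bounded curvature, and converge to $S(0)$ in $C^1$.

Apply Lemma \ref{lem_cone} with $\eps=\eps_j$. We get a shrinker $\Sigma_j$ with cone $C(\Gamma^0)$, and an isotopy $\{\Gamma^q\}_{q\in[0,1]}$ ending at the circles $S^1\x\{c_i\}$, $1\le i\le N$. Choose smooth functions $q(r)\in[0,1]$ and $\varphi(r)$ such that:
\begin{itemize}
\item $q=0$ near $r=0$, and $q=1$ for $r\ge r_j/2$. Moreover, $|rq'(r)|$ times the maximal speed of the isotopy is at most $1$. This is possible because $\int_0 dr/r=\infty$.
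\item $\varphi(r)=r$ for $r\le r_j/2$, $0\le\varphi'\le1$, and $\varphi$ is constant for $r\ge r_j$.
\end{itemize}
Near the origin, let $Z_j$ be the set
\[
\big\{(re^{i\vartheta},\varphi(r)h):0\le r\le2r_j,\ (\vartheta,h)\in\Gamma^{q(r)}\big\}.
\]
We continue it by the $N$ surfaces parallel to $S_j$ at the signed distances $c_i\varphi(r_j)$.

Thus $Z_j$ agrees with the cone of $\Sigma_j$ near the origin, and is smooth elsewhere. It is the union of $N$ nested closed sheets, each homeomorphic to $S(0)$, which meet only at the origin. The length bound in Lemma \ref{lem_cone} and the choice of $q$ give $\cH^2(Z_j\cap B_r)\le Cr^2$ for all $r$. Also, $|x_3|\le C(\eps_j+|x|)|x|$ on $Z_j$.

Apply Theorem \ref{thm_glue} to $\Sigma_j$ and $Z_j$ with $\eta_0=1/j$. The resulting surfaces are connected, because $\Sigma_j$ is connected and each sheet is attached to it. We will show that, for large $j$, the resulting family satisfies Theorem \ref{thm_main2}.

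For each $j$, take any admissible perturbation of the family, and let $\{M^j(t)\}_{-\delta_j\le t<0}$ and $\Phi_j$ be given by Theorem \ref{thm_glue}. Since these choices are arbitrary, it suffices to prove that the conclusion holds for some term of every subsequence. We keep the singular time at $t=0$, so that $T_1=\delta_j$ after a shift of time.

\subsubsection{Continuing the flows}
Let $u_0^j(x)$ be the number of sheets of $\Phi_j(Z_j)$ that enclose $x$. This is a phase function, and $e(u_0^j)=\cH^2\lfloor\Phi_j(Z_j)$. We have
\[
e(u_0^j)(B_r)\le\Lambda r^2\ \text{ for all }r,\qquad|x_3|\le(o(1)+C|x|)|x|\ \text{ on }\Phi_j(Z_j).
\]
Moreover, $\Phi_j(Z_j)$ lies within distance $o(1)$ of $S(0)$. Away from that neighborhood, $u_0^j=0$ outside $S(0)$ and $u_0^j=N$ inside.

Let $\eps=\eps(k,\Lambda)$ be as in Proposition \ref{prop_hole}. For a small $R>0$ \emph{independent of $j$}, the hypotheses of that proposition hold for all large $j$. Let $(\cM^j,u^j)$ be the resulting phase flows. We put $\mu^j(t)=\cH^2\lfloor M^j(t)$ for $t<0$. The measures converge as $t\uparrow0$ to $\mu^j(0)$, so this defines a cyclic integral Brakke flow on $[-\delta_j,\infty)$.

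We claim that, for fixed $j$, it is smooth near $(x,0)$ for every $x\in\Phi_j(Z_j)\setminus\{0\}$. Consider a blow-up limit at $(x,0)$. For $t\le0$ it is a static plane of multiplicity one. For $t>0$ it is supported in that plane by \ref{B_avoid}, and has multiplicity at most one by Lemma \ref{lem_const}. The function $u_0^j$ takes different values on the two sides of the sheet at $x$, and these values persist because $u^j$ is locally constant off the support. So by Lemma \ref{lem_lsc}, the multiplicity is at least one. The claim now follows from \ref{B_reg}.

At $(0,0)$ the density is greater than one, because $\Sigma_j$ is not a plane. So the whole flow is unit-regular, hence standard, and it satisfies (\ref{item_first}) of Theorem \ref{thm_main1}.

\subsubsection{An interval of singular times}
Fix $j$ large, and put $r=\eps R$. Choose an arc $\beta\subset\R^3\setminus\{0\}$ from $re_3$ to $-re_3$ that meets each sheet of $\Phi_j(Z_j)$ exactly once, transversely. By the previous step, for all small $t>0$ the arc meets $\spt\mu^j(t)$ in exactly $N$ transverse points, and $u^j(t)$ takes the values $0,1,\dots,N$ on its successive pieces.

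Suppose that, for such a time $t\le r^2$, the set $\spt\mu^j(t)$ is a smooth closed surface. Form the graph whose vertices are the complementary regions and whose edges are the components of the surface. It is a tree, because each component separates $\R^3$. Since $u^j(t)$ is constant on each region, $\beta$ passes through $N+1$ distinct regions. Therefore every path from the region containing $re_3$ to the region containing $-re_3$ meets each of the $N$ components crossed by $\beta$. These components separate different phases, so $\mu^j(t)\ge\cH^2$ on them.

By \eqref{eq_flat}, the two connected sets $\{x\in\bar B_r:\pm x_3>\kappa\max\{|x|,\sqrt t\}\}$ are disjoint from the support. Hence each vertical segment
\[
\{x'\}\x[-2\kappa\sqrt t,2\kappa\sqrt t],\qquad|x'|<(1-2\kappa)\sqrt t,
\]
is such a path, and it lies in $B_{\sqrt t}$. It follows that
\[
\mu^j(t)(B_{\sqrt t})\ge N(1-2\kappa)^2\pi t\ge(N-1)\pi t=(k+1)\pi t.
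\]
This contradicts \eqref{eq_hole}. So (\ref{item_sing}) of Theorem \ref{thm_main1} holds.

\subsubsection{The merged surface}
Now let $j\to\infty$. The total masses are bounded, so a subsequence of $\{\mu^j(t)\}_{t\ge0}$ converges to an integral Brakke flow $\nu(t)$. By \ref{B_avoid}, for $t\le T$ the supports lie within distance $o(1)$ of the track of $S(t)$. Since $u^j$ is locally constant off the support, away from that neighborhood it equals $0$ outside $S(t)$ and $N$ inside. So Lemma \ref{lem_lsc} gives
\[
\nu(t)\ge k\,\cH^2\lfloor S(t).
\]
On the other hand, let $\theta$ be the multiplicity of $\nu$ given by Lemma \ref{lem_const}. Since $R$ is independent of $j$, \eqref{eq_hole} gives $\nu(t)(B_{\sqrt t})\le(k+\frac12)\pi t$ for all small $t>0$. As $t\to0$ we have $\cH^2(S(t)\cap B_{\sqrt t})/\pi t\to1$. So $\theta\le k$ for small times, and hence for all times by monotonicity. Thus
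\[
\nu(t)=k\,\cH^2\lfloor S(t)\quad\text{for every }t\in(0,T).
\]
Proposition \ref{prop_reg} now shows that, for large $j$ in the subsequence, $\mu^j(t)=k\,\cH^2\lfloor S^j(t)$ on $[t_1,t_2]$ for a smooth flow $S^j\in\cU$. This finishes the proof of Theorem \ref{thm_main2}. \qed

\begin{rmk}\label{rmk_continue}
After time $T_1+t_2$, we may replace the flow by $k$ times any integral cyclic Brakke flow starting from $S'(t_2)$. The result is still standard. Indeed, it is cyclic, and from time $T_1+t_2$ on every point of its support has density at least $k$, so unit-regularity imposes no condition there.
\end{rmk}

\subsection{Proof of Theorem \ref{thm_main1}}

Apply Theorem \ref{thm_main2} to a shrinking round sphere $S(t)$, with $\cU$ so small that $S'(t_2)$ is strictly convex. By Huisken \cite{Hui84}, the MCF of $S'(t_2)$ stays convex and shrinks to a round point. By Remark \ref{rmk_continue}, we may continue our flow by $k$ times this one. We take $T_3=T_1+t_2$, and let $T_4$ be the extinction time. Note that $T_2\le T_1+t_1<T_3$, since the support is smooth at time $T_1+t_1$. \qed

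\subsection{Proof of Corollary \ref{cor_main}}

The first item holds in Theorem \ref{thm_main1} for $t\in(T_3,T_4)$. For the third item, we continue by the zero flow in Remark \ref{rmk_continue}.

For the second item, let $S(t)$ be a short-time flow of strictly mean convex tori, and choose $\cU$ so that $S'(t_2)$ is a strictly mean convex torus. At the first singular time of its flow, the tangent flow at a singular point is a multiplicity one sphere or cylinder, by White \cite{Whi03}. It cannot be a sphere, because the evolving surface is connected and has genus one. We conclude again by Remark \ref{rmk_continue}. \qed

\end{document}
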